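# Recognising Haken 3-manifolds is NP-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is NP-complete to decide whether a closed orientable triangulated 3-manifold is Haken. The problem remains NP-hard for hyperbolic manifolds, as does the problem of deciding whether a one-cusped hyperbolic 3-manifold contains a closed essential surface. The proof combines Agol's construction of small 3-manifolds from paths in the pants graph with a version of Hatcher's boundary slope theorem that is uniform in the size of the manifold.

## 1. Introduction

All 3-manifolds are compact and orientable. A closed surface in a 3-manifold is *essential* if it is embedded, orientable, of positive genus, incompressible and not boundary parallel. A closed irreducible 3-manifold is *Haken* if it contains an essential surface.

**Previous results.** Jaco and Oertel [JO] proved in 1984 that being Haken is decidable. Burton and Tillmann [BT] gave a practical algorithm for closed and cusped manifolds, which is doubly exponential in theory. Several related problems are known to lie in NP:

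- having incompressible boundary (Lackenby [La1, La2]);
- being irreducible and toroidal (Haraway and Hoffman [HH]);
- being fibred (Baroni [Ba]).

The known NP-hardness results for finding surfaces either constrain the genus [AHT, BDS, BMW] or concern special normal surfaces in a given triangulation [BHe]. To my knowledge, no hardness result was known for Haken recognition itself.

**New results.** A group has *property FA* if every action of it on a tree has a global fixed point.

**Theorem A.** *There is a polynomial-time algorithm which, given a 3-CNF formula Φ, produces triangulations of a closed hyperbolic 3-manifold M and of the exterior M° of a hyperbolic knot in M, with the following properties.*

1. *If Φ is satisfiable, then M and M° both contain closed essential surfaces.*
2. *If Φ is unsatisfiable, then neither does, and π₁M has property FA.*

**Theorem B.** *Deciding whether a closed orientable triangulated 3-manifold is Haken is NP-complete.*

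Thus, unless NP = coNP, there is no polynomial-time verifiable system of certificates for being non-Haken, even among hyperbolic manifolds. The main contribution is Theorem A. Membership in NP is a short deduction from Lackenby's work, given in §9.

**Method.** The difficulty is to exclude surfaces of every genus when Φ is unsatisfiable. Agol [Ag] built non-Haken manifolds of large Heegaard genus as follows. He places the curves of a path of pants decompositions on successive fibres of a surface bundle and twists highly along them. By Hatcher's theorem [Ha], every closed incompressible surface then misses the curves. A suitable path leaves no room for such a surface.

We add three things.

- Agol's argument gives no bound on the twisting, and we need a polynomial one. In §3 we show that twisting of linear size suffices if all twists have the same sign.
- In §5 we give short paths which force a surface group to fix a point in every action on a tree.
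- In §§6–8 we design a path which leaves room for a surface exactly when Φ is satisfiable.

## 2. Actions on trees

Actions are simplicial and without inversions. An element or subgroup is *elliptic* if it fixes a vertex. We use the same word for loops, and for fundamental groups of subspaces, meaning their images in the acting group.

Write |g| for the translation length of g, and C_g for its axis or fixed tree. The following are standard [CM, §1], [Se, §I.6]:

$$d(x,gx)=|g|+2d(x,C_g),\tag{2.1}$$

$$|gh|=|g|+|h|+2d(C_g,C_h)\quad\text{if }C_g\cap C_h=\emptyset.\tag{2.2}$$

Taking a vertex x of C_g nearest to C_h, we obtain

$$d(x,gx),\ d(x,hx)\le |g|+|h|+|gh|.\tag{2.3}$$

In particular we have *Serre's lemma*: if g, h and gh are elliptic, then ⟨g,h⟩ is elliptic.

**Lemma 2.1.** *Let Γ₁ and Γ₂ be elliptic subgroups with disjoint fixed trees, and let ε be an edge of the segment joining these trees. Then neither Γ₁ nor Γ₂ fixes ε, but Γ₁∩Γ₂ does. If g₁∈Γ₁, g₂∈Γ₂ and g₁⁻¹g₂ is elliptic, then g₁ or g₂ fixes ε.*

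*Proof.* The first assertion is clear. By Serre's lemma, g₁ and g₂ fix a common vertex. The edge ε separates this vertex from Fix Γ_i for some i, and then g_i fixes ε. ∎

## 3. A uniform version of Hatcher's theorem

Fix a triangulated pair of pants, the *model*, with a marked vertex on each boundary circle. A *block* is a compact oriented triangulated 3-manifold B together with disjoint subcomplexes of ∂B, each identified with the model, such that the rest of ∂B consists of annuli. In each annulus A we fix an embedded edge path m_A joining its two marked vertices.

Let 𝔅 be a finite set of blocks. A connected manifold N is *assembled from 𝔅* if it is obtained from finitely many copies of these blocks by gluing all the pants in pairs. The gluings use the identifications with the model and must reverse orientation.

The boundary of N consists of tori T_i, each a cyclic union of annuli. Let ℓ_i be the number of these annuli, λ_i the class of their cores, and μ_i the class of the union of their paths m_A. Orient these classes so that λ_i·μ_i = +1 in the boundary orientation.

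**Theorem 3.1.** *There is a constant κ = κ(𝔅) with the following property. Let N be assembled from 𝔅, and let π₁N act on a tree. Suppose that for every i some class q_iμ_i + n_iλ_i is elliptic, where*

$$q_i\ge1,\qquad n_i>\kappa\,q_i\ell_i.\tag{3.1}$$

*Then every π₁T_i is elliptic.*

As in [Ha] and [Fl], the proof rests on the vanishing of Thurston's intersection form. We apply this to one block at a time.

*Proof.* Implied constants depend only on 𝔅. Put a_i = |λ_i|, and write a_A = a_i for an annulus A⊂T_i. For a block B, let a_B be the sum of a_A over its annuli. For a pair of pants P, let a_P be the sum of the translation lengths of its three boundary circles.

**Step 1: an equivariant map.** We define an equivariant map f from the vertices of the universal cover Ñ to the vertices of the tree. We may choose it freely on orbit representatives.

In the universal cover of the model, fix one lift of each vertex. Choose the lifts of vertices on the same boundary circle to lie on the same boundary line. For each pair of pants P⊂N, map this cover into Ñ over P. Let g and h be fixed generators of π₁P such that g, h and gh represent the boundary circles, and take x as in (2.3).

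Send the chosen lifts of interior vertices to x. Send the chosen lifts on a boundary line with stabiliser ⟨λ⟩ to the vertex of C_λ nearest x. By (2.1), all these images lie within O(a_P) of x. Each edge of P has a lift joining a chosen vertex to a translate of a chosen vertex by a word of bounded length in g and h. So its endpoints are mapped O(a_P) apart.

For a vertex in the interior of an annulus A, choose a lift. Give it the same image as some boundary vertex of the component Ã of the preimage of A containing that lift. Map all remaining orbit representatives arbitrarily.

For an edge e of N, let w(e) be the distance between the images of the endpoints of a lift. We have shown that

$$w(e)=O(a_P)\quad\text{for every edge } e\subset P.\tag{3.2}$$

If a_i>0, all vertices of a component of the preimage of T_i map to the axis of the corresponding conjugate of λ_i. The torus group translates this axis. Signed distance along it therefore gives a real 1-cocycle θ_i on T_i with |θ_i(e)| = w(e). The hypothesis gives q_iθ_i(μ_i) + n_iθ_i(λ_i) = 0. Let θ_A be the restriction of θ_i to an annulus A⊂T_i.

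If a_i=0 and A⊂T_i, the vertices of Ã map into a segment fixed pointwise by its stabiliser. Again we obtain a cocycle θ_A on A with |θ_A(e)| = w(e).

Put Q_A = θ_A(λ_i)θ_A(m_A), with m_A oriented along μ_i. In both cases |θ_A(λ_i)| = a_i, and

$$\sum_{A\subset T_i}Q_A=-\frac{n_i}{q_i}\,a_i^2 .\tag{3.3}$$

**Step 2: the estimate in one block.** We claim that

$$\sum_{A\subset B}Q_A=O(a_B^2).\tag{3.4}$$

For a real function u on the edges of a tetrahedron, let s₁(u), s₂(u), s₃(u) be its sums over the three pairs of opposite edges. By the four-point condition in a tree, two of the numbers s_j(w) are equal. Choose such an equality in each tetrahedron of B. Also direct each edge e of each annulus so that θ_A(e) = w(e).

Let L be the vector space of real functions u on the edges of B such that:

- u satisfies the chosen equalities;
- on each annulus A, the values of u on the directed edges form a cocycle θ_A^u.

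Then w∈L. Only finitely many spaces L can occur. For each one, restriction to the edges lying in pants has a linear right inverse on its image. By (3.2) we may therefore write

$$w=r+h,\qquad r,h\in L,\qquad \|r\|_\infty=O(a_B),$$

where h vanishes on all edges lying in pants.

For an oriented triangle Δ with edges e₁, e₂, e₃ in cyclic order, put

$$\omega_\Delta=\sum_{j\in\mathbb Z/3}\big(w(e_j)h(e_{j+1})-w(e_{j+1})h(e_j)\big).$$

This changes sign with the orientation of Δ. The three pairs of opposite edges of a tetrahedron occur in the same cyclic order on all four faces. So the sum of ω_Δ over these faces is, up to sign,

$$\sum_{j\in\mathbb Z/3}\big(s_j(w)s_{j+1}(h)-s_{j+1}(w)s_j(h)\big).$$

This is the determinant with rows (1,1,1), s(w), s(h). It vanishes because two columns agree. Interior faces of B cancel, so

$$\sum_{\Delta\subset\partial B}\omega_\Delta=0.$$

Triangles in pants contribute nothing to this sum. For a triangle Δ in an annulus A, regard cocycles as piecewise constant closed 1-forms. Then

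$$\omega_\Delta=-2\int_\Delta\theta^w_A\wedge\theta^h_A .$$

Indeed, if the edges of Δ are directed cyclically, then w vanishes on them and both sides are zero. Otherwise we can number them so that u(e₃) = u(e₁)+u(e₂) for all u∈L. Both sides then equal w(e₂)h(e₁) − w(e₁)h(e₂).

Since θ_A^h vanishes on ∂A, the integral over A equals θ_A(λ)θ_A^h(m_A), where λ is the core of A. Hence the sum of θ_A(λ)θ_A^h(m_A) over the annuli of B is zero. It follows that

$$\sum_{A\subset B}Q_A=\sum_{A\subset B}\theta_A(\lambda)\,\theta^r_A(m_A)=O(a_B^2).$$

**Step 3: summation.** Each block has boundedly many annuli. By (3.3), (3.4) and Cauchy–Schwarz, there is κ = κ(𝔅) with

$$\sum_i\frac{n_i}{q_i}a_i^2\ \le\ \kappa\sum_A a_A^2\ =\ \kappa\sum_i\ell_i a_i^2 .$$

Condition (3.1) now forces every a_i to vanish. The commuting elliptic elements λ_i and q_iμ_i+n_iλ_i generate an elliptic subgroup of finite index in π₁T_i. So π₁T_i is elliptic. ∎

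## 4. Pants paths

A *path* in a compact oriented surface F is a sequence 𝒫₀,…,𝒫_r of pants decompositions with the following property. Cutting F along the curves common to 𝒫_{j−1} and 𝒫_j gives exactly one component K_j that is not a pair of pants. The *type* of the j-th step is the oriented homeomorphism type of K_j with its two decompositions.

There are two kinds of *elementary move*. An *A-move* replaces a curve in a four-holed sphere by one meeting it twice. An *S-move* replaces a curve in a one-holed torus by one meeting it once.

**Lemma 4.1.** *Let F have genus at most one and b boundary components. Any two pants decompositions of F are joined by O(b²) A-moves, up to an orientation-preserving homeomorphism preserving each boundary component. The moves can be found in polynomial time from the dual graphs.*

*Proof.* The dual graph, with its leaves labelled, determines the decomposition up to such a homeomorphism. A-moves realise all Whitehead moves on non-loop edges. Shrink the cycle, if there is one, to a loop. Make the remaining tree a caterpillar, and sort its leaves by adjacent transpositions. ∎

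A *closed path* is a path in which no curve belongs to every 𝒫_j, together with an orientation-preserving homeomorphism ψ that preserves each boundary component and takes 𝒫_r to 𝒫₀.

We use the Main Construction of [Ag, §2]. Arrange the decompositions on successive fibres of the mapping torus of ψ. Each curve persists for a cyclic interval of time. Drill out one copy of it during that interval, and call the result N.

Each pair of pants also persists for an interval, and gives one properly embedded pair of pants in N. These pants cut N into pieces K_j×I. The annuli of such a piece are ∂K_j×I, neighbourhoods of the old curves in K_j×0, and neighbourhoods of the new curves in K_j×1.

Suppose the step types lie in a fixed finite set. Ordering the boundary circles of a pair of pants identifies it with the model up to isotopy. Triangulate each type of piece once for each choice of orderings. Then N is assembled from a fixed finite set 𝔅, and each λ_i is the slope given by the fibres.

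**Lemma 4.2.** *After increasing κ(𝔅), filling any collection of boundary tori of N along slopes satisfying (3.1) gives a hyperbolic manifold of finite volume.*

*Proof.* The cores of the annuli of K_j×I are homotopically nontrivial, pairwise non-homotopic simple closed curves of K_j. So the block is a pared manifold. By Thurston's hyperbolisation theorem [Mo], it has a geometrically finite structure whose cusps are these annuli. The boundary of the convex core consists of thrice-punctured spheres, which are totally geodesic. Thus the cores glue to give a hyperbolic structure on N. (For elementary moves they are Agol's octahedral pieces.)

Choose η>0 so that the cusp neighbourhoods of circumference η are embedded and disjoint in every block of 𝔅. They assemble into disjoint horocusps of N. On their boundaries, λ_i has length η and μ_i has length at most κ′ℓ_i, where κ′ depends only on 𝔅.

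The filling slope has length at least n_iη − q_iκ′ℓ_i. This exceeds 2π when κ is large. Apply the Gromov–Thurston 2π-theorem [BH] and geometrisation. ∎

A *twisting* of a path is the result of finitely many operations of the following kind. Choose k, and apply a power of the Dehn twist about a curve of 𝒫_k to all of 𝒫_k,…,𝒫_r. Adjust ψ accordingly if the path is closed. Each step is changed only by a homeomorphism. The record of which curves bound which pants, and of when each curve is replaced, is unchanged.

**Lemma 4.3.** *Fill every T_i along a slope meeting λ_i once. The result is an open book with page F. The cores of the filling tori are the binding and the curves of a twisting of the path, placed on successive pages.*

*Proof.* For a drilled curve, such a filling amounts to cutting along the fibre containing it and regluing by a power of the twist about it. On a boundary torus of the mapping torus, such a filling makes the boundary of each fibre a longitude. ∎

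## 5. Forcing a surface group to be elliptic

We treat two cases together.

- **(P)** F is planar with at least four boundary components, and c is an arc joining two different boundary components.
- **(G)** F has genus one and nonempty boundary, and c is a nonseparating curve.

A *necklace along c* is a pants decomposition each of whose curves crosses c exactly once. Its pants, called *beads*, form a linear chain in case (P) and a cyclic chain in case (G). In each bead, c is a single arc joining two boundary circles. The third circle lies in ∂F.

**Lemma 5.1.** *Let π₁F act on a tree. Suppose that Γ = π₁(F∖c), the components of ∂F, and the curves of some necklace along c are elliptic. Then π₁F is elliptic.*

*Proof.* Let α₀,…,α_k be the circles met by c, in order. In case (P), α₀ and α_k lie in ∂F. In case (G), α_k = α₀.

Take a parallel copy c′ of c, and use its initial point on α₀ as basepoint. Let t_j be the loop that follows c′ to α_j, goes round α_j, and returns along c′. Choose the direction round α_j so that the loop crosses c just before regaining c′.

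Then π₁F = ⟨Γ,t_j⟩ for each j. The loop u_j = t_jt_{j−1}⁻¹ lies in Γ, and generates the group of the annulus obtained by cutting the j-th bead along c. In case (P), the u_j generate Γ. In case (G), they do so together with g = [c′], and t_k = gt₀g⁻¹.

Suppose π₁F is not elliptic. Then each Fix t_j is disjoint from Fix Γ. Let ε_j be the first edge of the segment from Fix Γ to Fix t_j.

By Serre's lemma, t_{j−1}, t_j and u_j have a common fixed vertex. Hence ε_{j−1} = ε_j, and u_j fixes this edge. So all ε_j equal one edge ε, which is fixed by all u_j. In case (G), we also have gε₀ = ε_k. Thus Γ fixes ε, which is absurd because ε is not in Fix Γ. ∎

Let 𝒫 be a pants decomposition of F. In case (P), suppose that c lies in one of its pants R. In case (G), suppose that c is a curve of 𝒫 with the same pair of pants on both sides. A *sweep from c* is a path of elementary moves starting at 𝒫 such that:

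- each curve of 𝒫 is replaced exactly once, and no new curve is replaced;
- the first curve replaced is the third boundary circle of R in case (P), and c in case (G);
- each later curve, when replaced, bounds a pair of pants that already has a new curve in its boundary.

Sweeps exist because the dual graph is connected. A twisting of a sweep is a sweep.

**Lemma 5.2.** *Every sweep from c ends in a necklace along c.*

*Proof.* We show by induction that c crosses each new curve once, misses the remaining old curves, and meets each pair of pants in at most one arc, joining different boundary circles. In case (G) this holds after the first move, which is an S-move. In case (P) it holds at the start.

Let β be the next curve to be replaced. It is the third boundary circle of a pair of pants met by c. It separates F. This is clear in case (P). In case (G) it holds because β misses both c and the first new curve, and these two cross once.

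So the pair of pants on the other side of β misses c. In the four-holed sphere around β, the intersection with c is a single arc. The curve β is the frontier of a neighbourhood of this arc and the two circles it joins. Any curve with intersection number two with β therefore crosses the arc once. ∎

Now let G be a surface of genus one with b≥1 boundary components. Take a pants decomposition of G and a nonseparating curve c in it. Number the pants R₁,…,R_b of the planar surface G∖c so that each F_k = R₁∪…∪R_k is connected. A *filter* is a path of the following form.

1. For k = 2,…,b, perform a sweep in F_k from the arc of R_k that joins its two boundary circles not glued to F_{k−1}.
2. Perform O(b²) A-moves in G∖c so that c has the same pair of pants on both sides.
3. Perform a sweep in G from c.

A filter has length O(b²), and a twisting of a filter is a filter.

**Proposition 5.3.** *Let π₁G act on a tree. If the components of ∂G and all curves of some filter are elliptic, then π₁G is elliptic.*

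*Proof.* The group π₁F₁ is elliptic by Serre's lemma. The complement of the sweeping arc in F_k deformation retracts to F_{k−1}. By Lemmas 5.1 and 5.2 and induction, every π₁F_k is elliptic. Since F_b = G∖c, one more application of these lemmas finishes the proof. ∎

## 6. The construction

### 6.1 A colouring problem

We may assume that Φ is nonempty and that each clause has three literals. Following Tovey [To], replace the occurrences of each variable by distinct new variables, and add a cycle of implications forcing these to be equal. Now every clause has two or three literals. Every variable occurs exactly three times, with both signs present.

Let X be the set of occurrences. We define two families of subsets of X.

- 𝒞⁺ consists of the clauses.
- For each variable, let x, y, z be its occurrences, where y and z have the same sign. Put {x,y} and {x,z} in 𝒞⁻.

A colouring X→{+,−} is *valid* if, for each sign σ, every C∈𝒞^σ contains an element of colour σ.

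A valid colouring exists exactly when Φ is satisfiable. Given a satisfying assignment, colour the true occurrences + and the others −. Conversely, in a valid colouring the occurrences coloured + are mutually consistent and meet every clause.

A *+ cluster* is a clause. A *− cluster* is the set of three occurrences of one variable. For each σ, the σ clusters partition X, and each member of 𝒞^σ lies in one of them.

### 6.2 Gadgets

To a σ cluster Z we associate a planar surface K, its *gadget*. It is a linear chain of 3|Z| beads. Apart from the two ends of the chain, it has one boundary circle for each bead. Label these circles by Z×{0,1,2}.

We divide K into *gates* J_C, one for each C∈𝒞^σ contained in Z.

- If σ = +, the only gate is K itself.
- If σ = −, write Z = {x,y,z} as above. The first four beads form J_{\{x,y\}} and carry the labels (y,0), (y,1), (y,2), (x,1). The other five beads form J_{\{x,z\}}.

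Choose disjoint curves v_x⊂K, for x∈Z, such that v_x cobounds a pair of pants with the circles (x,1) and (x,2). Choose them so that v_x misses J_C when x∉C. When x∈C, the intersection v_x∩J_C, taken in minimal position, is an essential curve or a nonempty family of essential arcs.

In one bead of each gate J_C, let δ_C be the essential arc with both ends on the labelled circle. It separates the other two boundary circles of that bead.

Let d_C denote distance in the arc-and-curve graph of J_C. The vertices of this graph are isotopy classes of essential arcs and curves, and its edges record disjointness. The graph is connected. Up to homeomorphism there are only finitely many pairs of vertices that cross at most once. So there is a constant D≥1 bounding the distance between any such pair, in every gate.

Each gate is a sphere with at least five holes. A pseudo-Anosov map of it moves every vertex arbitrarily far under iteration [MM]. In each gate, apply to the curves v_x a high power of a pseudo-Anosov map that is the identity on the boundary. We thereby arrange that

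$$d_C(\delta_C,\nu)>4D\quad\text{for every }x\in C\text{ and every component }\nu\text{ of }v_x\cap J_C.\tag{6.1}$$

(High-distance gluings are also used to control surfaces in the reduction of [BDS].)

Extend the curves v_x to a pants decomposition of K. It shares no curve with the decomposition into beads. Indeed, a curve between beads inside a gate misses δ_C, so it crosses the curves v_x by (6.1). The curve between two gates separates (x,1) from (x,2), so it crosses v_x.

Passing from the bead decomposition to this new one is a *gadget step*. There are only three kinds of cluster, and we make all the above choices once for each kind. Together with the elementary moves, this fixes a finite set of blocks 𝔅. Fix an integer κ for which Theorem 3.1 and Lemma 4.2 hold. None of these choices depends on Φ.

### 6.3 The manifolds

Let G have genus one and b = 3|X| boundary components. For each sign σ, define a path Π^σ in G as follows. Begin with a sweep from a nonseparating curve γ^σ. Divide the resulting necklace into consecutive chains, one for each σ cluster. Identify each chain with the gadget of that cluster, and perform the gadget steps.

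This labels ∂G by X×{0,1,2}. The last decomposition of Π^σ contains all the curves v_x.

Form a closed path by concatenating the following pieces, using label-preserving homeomorphisms to match their ends:

1. Π⁺;
2. A-moves that keep every v_x, leading to the last decomposition of Π⁻;
3. Π⁻ in reverse;
4. A-moves, then a filter, then A-moves leading back to the start of Π⁺.

The connecting moves come from Lemma 4.1. For piece 2, apply that lemma to the complement of the pants cut off by the curves v_x. The closed path has length O(b²). Let N be the associated drilled manifold.

Put q_i = 2 on the tori belonging to γ⁺, γ⁻ and the curves v_x. Put q_i = 1 on all other tori. Let n_i = 2κℓ_i+1. Define M by filling each T_i along q_iμ_i+n_iλ_i. Define M° in the same way, but leave the torus of γ⁺ unfilled. Both manifolds are hyperbolic by Lemma 4.2.

The construction takes polynomial time. The gluing pattern of the O(b²) blocks is computed from dual graphs. Each filling slope is a normal curve with polynomially many arcs. We subdivide to make it simplicial, then attach a triangulated 2-handle and 3-ball.

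### 6.4 A decomposition of M

By Lemma 4.3, M is obtained from an open book with page G by replacing neighbourhoods of γ⁺, γ⁻ and the curves v_x with solid tori U⁺, U⁻ and U_x. The page slope winds twice round each of these solid tori.

The path in this open book is a twisting of the original one. It still has the description in §6.3, because twisting preserves sweeps and filters and changes each gadget step only by a homeomorphism. From now on our notation refers to this twisted path.

Let G₀ be a page in the filter, and let G₁ be a page containing all the curves v_x. The closed surface Σ = G₀∪G₁ splits the open book into two halves, containing γ⁺ and γ⁻ respectively. Thus

$$M=H^+\cup H^-\cup\bigcup_{x\in X}U_x,\qquad H^\sigma=(G\times I)\cup U^\sigma ,$$

with the following properties.

**(a)** The product G×I in H^σ carries Π^σ. The solid torus U^σ is attached along an annulus around γ^σ×0. The page G₀⊂∂H^σ is obtained from G×0 by replacing this annulus with the complementary annulus in ∂U^σ. The page G₁ corresponds to G×1.

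**(b)** Each U_x meets H^σ in an annulus around v_x×1. The two annuli, one for each σ, make up ∂U_x.

**(c)** The surface Σ₀ = H⁺∩H⁻ is Σ with annuli around the curves v_x removed. It is connected, because every component of G₁∖⋃v_x contains a boundary circle of G. (This is the purpose of the circles labelled (x,0).)

**(d)** In the copy of G belonging to H^σ, some of the necklace curves cut G into the gates J_C, for C∈𝒞^σ. By Lemma 5.2, γ^σ∩J_C is a single essential arc crossing δ_C once. The arc δ_C misses v_x for all x∉C, and (6.1) holds.

The same description applies to M°, with U⁺ replaced by T²×I.

## 7. An action on a tree gives a colouring

**Proposition 7.1.** *Suppose π₁M° acts on a tree without a global fixed vertex, and that the slope on ∂M° used to obtain M is elliptic. Then there is a valid colouring.*

*Proof.* By Theorem 3.1, every π₁T_i is elliptic. So all curves of the path, the components of ∂G, and the groups π₁U^σ and π₁U_x are elliptic. By Proposition 5.3, π₁G₀ is elliptic.

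**Step 1: each π₁H^σ is elliptic.** Choose a basepoint in G×0 away from the annulus around γ^σ. Put Γ = π₁(G∖γ^σ). This group lies in π₁G₀, so it is elliptic. Apply Lemma 5.1 to the necklace in Π^σ. It shows that π₁(G×I) is elliptic.

Let t be a loop in G×0 crossing γ^σ once. Let t′ be a loop in G₀ that agrees with t outside the attaching annulus and crosses the complementary annulus instead. Then

$$\pi_1(G\times I)=\langle\Gamma,t\rangle,\qquad \pi_1G_0=\langle\Gamma,t'\rangle .$$

The element t⁻¹t′ is represented, up to conjugacy, by a loop on the torus of γ^σ meeting the page slope once. It is therefore elliptic. Together with the page slope, it generates the group of that torus. By van Kampen's theorem,

$$\pi_1H^\sigma=\langle\pi_1(G\times I),\ \pi_1G_0\rangle.\tag{7.1}$$

Suppose these two subgroups had disjoint fixed trees. By Lemma 2.1, an edge between them would be fixed by Γ and by one of t and t′. It would then be fixed by one of the two subgroups, contrary to the same lemma. So π₁H^σ is elliptic.

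**Step 2: the colouring.** Take a basepoint in Σ₀. By (b) and (c), the groups π₁H⁺ and π₁H⁻ generate π₁M°. Their fixed trees are therefore disjoint. Let ε be an edge of the segment joining them. It is fixed by π₁Σ₀.

For each x∈X, choose loops t_x⁺⊂∂H⁺ and t_x⁻⊂∂H⁻ that agree in Σ₀, cross the annulus around v_x once, and miss the annuli around the other curves v_y. Then (t_x⁺)⁻¹t_x⁻ is conjugate into π₁U_x, so it is elliptic. By Lemma 2.1, at least one of the two loops fixes ε. Give x a colour σ such that t_x^{−σ} fixes ε.

**Step 3: the colouring is valid.** Suppose some C∈𝒞^σ has no element of colour σ. Then t_x^σ fixes ε for every x∈C. Let Σ_C⊂∂H^σ be the union of Σ₀ and the annuli around v_x for x∈C. Its fundamental group fixes ε.

We claim that π₁Σ_C→π₁H^σ is onto. This does not depend on the basepoint, so we take an endpoint of δ_C×0. By (d), Σ_C contains G₀, ∂G×I and δ_C×1.

Close up δ_C×1 inside ∂G×I to a based loop. In G×I, this loop is homotopic to one crossing γ^σ once. Together with Γ⊂π₁G₀, it generates π₁(G×I). The claim follows from (7.1).

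Hence π₁H^σ fixes ε, contradicting Lemma 2.1. ∎

**Proof of Theorem A(2).** Let Φ be unsatisfiable. An action of π₁M pulls back to an action of π₁M° in which the filling slope acts trivially. So π₁M has property FA by Proposition 7.1.

A connected closed essential surface in M or M° would split the fundamental group as an amalgam or an HNN extension. This splitting is nontrivial: if the surface group surjected onto the group of one side, that side would be a product [He, Theorem 10.2]. In M°, the peripheral group is elliptic in the Bass–Serre tree of the splitting. In both cases we contradict Proposition 7.1. ∎

## 8. A colouring gives an essential surface

A properly embedded disc is *essential* if its boundary is essential in the boundary of the manifold. We first record a standard gluing criterion.

**Lemma 8.1.** *Suppose disjoint properly embedded annuli cut a 3-manifold Y into irreducible pieces in which the annuli are incompressible. Suppose no piece contains an essential disc meeting the cores of the annuli in at most one point. Then Y is irreducible and has incompressible boundary.*

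*Proof.* Irreducibility follows by an innermost circle argument. Suppose Y contains an essential disc, and choose one meeting the annuli minimally. Surgery removes circles of intersection and arcs that are inessential in the annuli. So the disc itself, or an outermost subdisc, is an essential disc in one piece meeting the cores at most once. ∎

The next lemma is close to results of Masur and Schleimer on discs in I-bundles [MS, §12]. We need to allow one inessential arc, so we give a proof.

**Lemma 8.2.** *Let J be a compact orientable surface. Let E be a properly embedded disc in J×I meeting ∂J×I in a nonempty union of vertical arcs. Call the arcs of ∂E in J×1 top arcs, and those in J×0 bottom arcs. Suppose at most one of all these arcs is inessential in J. Then some essential top arc and some essential bottom arc have disjoint representatives in J.*

*Proof.* Regard E as a 2k-gon whose vertices are the vertical arcs. Its sides are alternately top and bottom arcs. Arcs in E joining the same two vertices project to properly homotopic arcs in J. If k = 1, the two sides are therefore both essential and are isotopic. Assume k≥2.

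Perturb E so that the height function is Morse on its interior, with distinct critical values. Each regular level consists of circles and k arcs, and the arcs match the vertices in pairs.

Represent each level arc by a chord of a convex 2k-gon. Level arcs are disjoint, so no two chords that occur cross. The chords include all the sides. Each chord belongs to a noncrossing perfect matching, so it joins vertices of opposite parity.

The matching changes only at a saddle joining two different level arcs. There, two opposite sides of a quadrilateral of chords are replaced by the other two. By parity, neither diagonal of this quadrilateral is a chord. So the quadrilateral is one of the regions into which the chords cut the polygon. Its four sides have disjoint representatives in J, namely the frontier arcs of a neighbourhood of the X-shaped singular level component.

The matching begins as the set of bottom sides and ends as the set of top sides. So the boundaries of the saddle quadrilaterals sum, mod 2, to the boundary of the polygon. It follows that every region is a saddle quadrilateral.

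The dual graph of the regions is a tree. Either there is just one quadrilateral, or at least two quadrilaterals have three sides on the polygon. In either case, some quadrilateral has two adjacent sides that are essential sides of the polygon. One is a top arc and the other is a bottom arc. ∎

Fix a valid colouring and a sign σ. Let W be the set of elements of colour σ. In the product G×I⊂H^σ, put

$$\Lambda=(\gamma^\sigma\times0)\ \cup\ \bigcup_{x\in W}(v_x\times1).$$

**Lemma 8.3.** *Every essential disc in G×I meets Λ at least twice.*

*Proof.* Suppose an essential disc E meets Λ at most once. Let 𝒜 be the union of the vertical annuli over the curves separating the gates. Put ∂E, Λ, ∂𝒜 and ∂G×{0,1} in pairwise minimal position, with ∂E vertical in ∂G×I. Remove the circles of E∩𝒜 by an isotopy.

If E misses 𝒜, put E′ = E. In this case E′ meets ∂G×I, because G×0 and G×1 are incompressible.

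Otherwise, let E′ be an outermost subdisc cut off by an arc a⊂𝒜. If a spans its annulus, make it vertical. If it does not, push its middle across the annulus into the opposite horizontal face. This replaces a by two vertical arcs and one inessential horizontal arc.

In every case, E′ lies in J_C×I for some C∈𝒞^σ. With at most one exception, which is inessential, its top and bottom arcs come from subarcs of ∂E. These are essential in J_C by minimal position.

By Lemma 8.2, there are disjoint essential arcs α₀ and α₁ in J_C such that α₀ crosses γ^σ at most once and α₁ crosses the curves v_x, for x∈W, at most once.

The colouring is valid, so there is x∈C∩W. Let ν be a component of v_x∩J_C. By (d), consecutive terms of

$$\delta_C,\quad \gamma^\sigma\cap J_C,\quad \alpha_0,\quad \alpha_1,\quad \nu$$

cross at most once. Hence d_C(δ_C,ν)≤4D, contradicting (6.1). ∎

**Proof of Theorem A(1).** Take a valid colouring. Let Y^σ be the union of H^σ and the solid tori U_x with x of colour σ. Then M = Y⁺∪Y⁻. The common boundary S of the two pieces is homeomorphic to Σ, and so has genus b+1.

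Each Y^σ is obtained from G×I by attaching solid tori along annuli around Λ. Each annulus winds twice round its solid torus, so a meridian disc meets its core at least twice. By Lemmas 8.3 and 8.1, S is incompressible in both Y⁺ and Y⁻. Hence S is essential in M.

The surface S lies in M° and remains incompressible there. Its genus exceeds one, so it is not boundary parallel. ∎

## 9. Membership in NP

Theorem A gives the hardness in Theorem B. For membership we use the following known results. Here t is the number of tetrahedra, after subdividing to a simplicial triangulation.

**(N1)** A closed Haken manifold contains a connected essential normal surface of weight 2^{O(t)} ([JO], [JT], and [HLP, Lemma 6.1]).

**(N2)** The connectedness, orientability and Euler characteristic of a normal surface can be computed in time polynomial in t and the logarithm of its weight [AHT].

**(N3)** Let M′ be the result of cutting along an orientable normal surface. The regions between parallel normal pieces form an I-bundle in M′, the *parallelity bundle*. Within the same time bound, one can compute a handle structure for its complement, the topological type of each of its components, and the locations of their vertical boundary annuli [La1, Theorem 9.3]. The orbit-counting algorithm of [AHT] also determines which boundary circles of these annuli lie on the same component of the horizontal boundary. These data determine M′; compare [HH].

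**(N4)** Irreducibility of closed orientable 3-manifolds with b₁>0 is in NP [La1, Theorem 1.6].

Call a 3-manifold *good* if each component is irreducible with incompressible boundary. The certificate begins with a connected orientable normal surface S with χ(S)≤0, checked by (N2). The input manifold is irreducible, with S incompressible, exactly when the cut manifold M′ is good.

The only obstacle to certifying this is that the bases of the I-bundles may have exponentially large genus. Components of the bundle with closed base are good components of M′, and we discard them.

Consider any other base that has a handle or at least two crosscaps. Cut off a subsurface with one boundary circle that contains all its handles and crosscaps. We obtain

$$M'=Y\cup E_1\cup\dots\cup E_k .$$

Here each E_j is an I-bundle over a surface with χ<0 and one boundary circle, attached to Y along its vertical annulus. By (N3), we can triangulate Y, with these annuli marked, in polynomial time.

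**Claim.** *M′ is good if and only if all of the following hold:*

1. *Y is irreducible;*
2. *no essential disc in Y meets the cores of the annuli at most once;*
3. *each annulus is incompressible in Y, or is the only annulus on a ball component of Y.*

*Proof.* Assume 1–3. A ball as in condition 3 gives an I-bundle over a closed surface with χ≤0, which is good. No E_j contains an essential disc meeting the core of its annulus at most once. So Lemma 8.1 applies to all other components.

Conversely, suppose M′ is good. A sphere in Y bounds a ball in M′. This ball misses each E_j, because E_j meets ∂M′. This gives condition 1.

Every horizontal boundary component of every E_j is nonplanar, so none lies in a disc in ∂M′. Hence a disc in Y missing the annuli is inessential. A disc meeting the cores once would exhibit some handlebody E_j as a boundary connected summand of M′, which is impossible. This gives condition 2.

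If an annulus is compressible, its two boundary circles bound discs in ∂M′. These discs contain no horizontal boundary component of any E_j. Together with the annulus they form a sphere component of ∂Y, which bounds a ball. This gives condition 3. ∎

Conditions 1–3 do not depend on the bundles E_j. Replace every E_j by (one-holed torus)×I. We obtain, in polynomial time, a triangulated manifold M″ that is good exactly when M′ is.

Every component of M″ has nonempty boundary, and no boundary component is a sphere. So the double of each component has b₁>0. The double is irreducible exactly when that component is good.

The rest of the certificate consists of the certificates (N4) for these doubles. By (N1), a certificate of polynomial size exists whenever the input manifold is Haken. This proves Theorem B. ∎
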